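\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newcommand{\bV}{{\boldsymbol V}}
\newcommand{\bE}{{\boldsymbol E}}
\newcommand{\bG}{{\boldsymbol G}}
\newcommand{\ba}{{\boldsymbol a}}
\newcommand{\bone}{{\boldsymbol 1}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}

\begin{document}

\title{Markov Neighborhood Regression for Tomography of\\ Projected Entangled Pair States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a polynomial-time method for learning projected entangled pair states (PEPS) from single-site measurements. The method replaces the many-body problem by one small regression for each bond. The rest of the network enters this regression only through a nuisance matrix, whose condition number is controlled by a Markov neighborhood of the bond. For an injective PEPS with well-conditioned tensors on an unknown bounded-degree graph with $p$ sites, of order $\log p$ copies suffice to recover the graph. With $n$ copies the expected infidelity of the estimated state is of order $p/n$, which is minimax optimal. No spectral gap or decay of correlations is assumed, and the network is never contracted. The method extends to networks on the square lattice that are injective only on blocks of sites. As a consequence, any PEPS of fixed physical and bond dimensions on a large torus can be learned in polynomial time, with its original bond dimension, after an inverse-polynomial random perturbation of its tensors.
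\end{abstract}

\section{Introduction}

Experiments can now prepare quantum states of hundreds of particles. Such a state has far more parameters than the number of copies that can be measured, so its estimation, known as tomography, needs a structured model. The standard models are tensor networks: matrix product states in one dimension, and projected entangled pair states (PEPS) in higher dimensions \citep{VC04}. The former can be learned in polynomial time \citep{Cramer10}, and related methods apply to mixed states on a chain \citep{Fanizza23}. These methods use the fact that one bond cuts a chain into two parts. A lattice has no such cut, and the efficient tomography of PEPS has been a long-standing problem. See \citet{AA24} for a survey of quantum state learning.

One approach is to fit the whole network. A PEPS has polynomially many parameters, so polynomially many copies suffice, either by selection from a net of hypotheses \citep{BO21} or by constrained least squares \citep{QZ25}. These estimators are not known to be computable in polynomial time. Even the evaluation of one candidate is an obstacle. Exact contraction of a PEPS is hard on average \citep{Haferkamp20}, and local expectations remain hard to compute for injective tensors with a constant condition number \citep{Harley25}.

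A second approach uses the parent Hamiltonian. An injective PEPS is the unique ground state of a local Hamiltonian determined by its local marginals \citep{PG08}. If this Hamiltonian has a spectral gap, approximate marginals determine the state approximately, which is the certification argument of \citet{Cramer10}. This argument does not produce the tensors. Moreover, injectivity does not imply a gap, since injective PEPS can reproduce the correlations of critical classical models \citep{VWPC06,PG08}.

Other methods treat different classes of states. States prepared by constant-depth unitary circuits on a lattice can be learned efficiently \citep{Huang24,KKR24,LL25}, but their correlations have a finite range. Gibbs states can be learned at any fixed temperature \citep{BLMT24,CAN25,Berg26,Yang26}, at a cost that grows at least exponentially with the inverse temperature.

This paper proposes a method based on the Markov neighborhood regression of \citet{LXJ20}. Those authors showed that inference for one coefficient of a high-dimensional linear model can be made from a small subset regression, provided that the subset contains the true features and the Markov blanket of the variable concerned. We show that the tensors of a PEPS can also be estimated from subset regressions, and that a Markov neighborhood controls the precision of each regression. For injective PEPS, the method recovers the graph and the tensors, and it estimates the state at the minimax rate. For generic PEPS on a torus, including those with one qubit per site, it recovers the tensors and the state in polynomial time. To our knowledge, no polynomial-time guarantee was previously available for either class.

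Several other ingredients are borrowed. \citet{Molnar18} proved that a normal PEPS determines its tensors up to gauge. They identified the matrices on a bond with physical operators that can be moved across it, and compared two regions that differ by one site. Our pilot estimator is a local, noise-stable and algorithmic form of their argument. The local marginals are estimated by classical shadows \citep{HKP20}. The last step is a one-step correction in the sense of Le Cam, and its analysis uses conditional centering as in the coding method of \citet{Besag74}.

Section 2 presents the method, its guarantees and its computational cost. Section 3 discusses its limitations. The conditions and all proofs are collected in the Appendix.

\section{Markov Neighborhood Regression for PEPS}

\subsection{Injective PEPS}

Let $\bG=(\bV,\bE)$ be a simple graph on $p$ sites. Each edge $e$, called a bond, has a dimension $D_e\ge2$. Each of its two endpoints carries a copy of $\mC^{D_e}$, called a leg, and the two legs are joined by the unit vector $\omega_e=D_e^{-1/2}\sum_a\ket a\otimes\ket a$. The legs of site $v$ form a space of dimension $r_v=\prod_{e\ni v}D_e$, and the tensor $A_v$ is a linear map from this space to the physical space $\mC^q$. The PEPS is the unit vector
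\begin{equation}\label{model}
\psi\ \propto\ \Big(\bigotimes_{v\in\bV}A_v\Big)\bigotimes_{e\in\bE}\omega_e .
\end{equation}
It is {\it injective} if every $A_v$ is injective. Since
\begin{equation}\label{transpose}
(M\otimes I)\omega_e=(I\otimes M^T)\omega_e,
\end{equation}
the state is unchanged when an invertible matrix $G$ is absorbed into the tensor at one end of a bond and $G^{-T}$ into the tensor at the other end. A {\it version} of the tensors is any family obtained from $(A_v)$ by such changes of gauge and by nonzero scalar factors.

For $B\subset\bV$, let $\rho_B$ be the marginal of $\psi\psi^*$ on $B$. Let $A_B$ be the map from the legs pointing out of $B$ to the physical space of $B$ that inserts $\omega_e$ on every bond inside $B$ and then applies $\bigotimes_{v\in B}A_v$. For a bond $e=\{u,v\}$, this gives $A_e=(A_u\otimes A_v)J_e$, where $J_e$ is the isometry that inserts $\omega_e$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $A^+$ for the pseudo-inverse.

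The data come from $n$ copies of $\psi$, with every site measured separately. An outcome $x$ is recorded as a Hermitian matrix $S_x$ that is unbiased for the state of the site. For example, one may measure in a Haar-random basis and record $S_x=(q+1)\ket x\bra x-I$. If a site consists of qubits, one may instead measure each qubit in a random Pauli basis. The average $\hat\rho_B$ of $\bigotimes_{v\in B}S_{x_v}$ over a batch of copies is unbiased for $\rho_B$. The loss of an estimate $\hat\psi$ is its infidelity $\ell(\hat\psi,\psi)=1-|\langle\hat\psi,\psi\rangle|^2$, which equals the squared trace distance.

Following the terminology of \citet{LXJ20}, we call $N\subset\bV\setminus B$ a {\it Markov neighborhood} of $B$ if it contains every site outside $B$ that is adjacent to $B$. The method is motivated by the following fact.

\begin{lemma}\label{lem1}
Let $N$ be any Markov neighborhood of $B$ such that $A_N$ is injective, with condition number $\kappa_N$. Then $\rho_B=A_B\sigma_BA_B^*$, where $\sigma_B$ is positive definite and has condition number at most $\kappa_N^2$.
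\end{lemma}

The matrix $\sigma_B$ depends on the entire network, and computing it is a contraction problem. However, it cancels from a regression. Let $K$ be any matrix such that $KA_e$ is invertible. By Lemma \ref{lem1}, the least squares criterion $\tr\{(I-\Gamma K)\rho_e(I-\Gamma K)^*\}$ is minimized by
\begin{equation}\label{popreg}
\Gamma_e=\rho_eK^*(K\rho_eK^*)^{-1}=A_e(KA_e)^{-1},\qquad\text{and}\qquad (I-\Gamma_eK)\psi=0 .
\end{equation}
Thus {\it the regression coefficient depends on two tensors only, and the conditioning of the design is controlled by a Markov neighborhood, however strong the long-range correlations are.} Lemma \ref{lem1} also identifies the graph of an injective PEPS. Indeed, $\rho_v$ has rank $r_v$ and $\rho_{\{u,v\}}$ has rank $r_ur_v/D_{uv}^2$, where $D_{uv}=1$ for nonadjacent sites. These observations lead to the following algorithm, in which $\Delta$ bounds the degree and $\gamma>0$ is a threshold.

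\begin{algorithm}[Markov neighborhood regression for PEPS]\label{alg1}
Split the copies into batches $0,1,\ldots,2\Delta-1$, each of size $\lfloor n/(2\Delta)\rfloor$.
\begin{itemize}
\item[(a)] (Markov blanket estimation) Using batch 0, count the eigenvalues above $\gamma$ of $\hat\rho_v$ and of $\hat\rho_{\{u,v\}}$, and denote the counts by $\hat r_v$ and $\hat r_{uv}$. Join $u$ and $v$ by a bond of dimension $(\hat r_u\hat r_v/\hat r_{uv})^{1/2}$ whenever this number exceeds 1.

\item[(b)] (Pilot estimation) Using batch 0, regress the operators at one end of each bond on those at the other end, and assemble pilot tensors $\tilde A_v$ from the fits with nearly zero residual. The details are given in Algorithm \ref{algS1} of the Appendix.

\item[(c)] (Subset regression) Color the bonds greedily with the colors $1,\ldots,2\Delta-1$ so that bonds sharing a site have different colors. For $e=\{u,v\}$, compute $\hat\rho_e$ from the batch of its color, and set
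\[
K_e=J_e^*(\tilde A_u^+\otimes\tilde A_v^+),\qquad
\hat\Gamma_e=\hat\rho_eK_e^*(K_e\hat\rho_eK_e^*)^{-1}.
\]
With $\tilde A_e=(\tilde A_u\otimes\tilde A_v)J_e$ and the linear maps $\Lambda_{u,e}$ of Lemma \ref{lem3}, return
\[
\hat A_u=\tilde A_u+\sum_{e\ni u}\Lambda_{u,e}[\hat\Gamma_e-\tilde A_e].
\]
These tensors define $\hat\psi$ through (\ref{model}).
\end{itemize}
If an operation is undefined or an output tensor is not injective, return a fixed state.
\end{algorithm}

The algorithm is analyzed under conditions (A1)--(A3) of the Appendix. They bound the degree by $\Delta$ and the condition number of each tensor by $\kappa$. Throughout, $O(t)$ denotes a quantity of norm at most $(q\kappa)^ct$, where $c$ depends only on $\Delta$. A matrix $A$ is {\it well conditioned} if it is injective and both $A$ and $A^+$ are $O(1)$. We take $\gamma=(q\kappa)^{-c_1}$ and $\eta_0=(q\kappa)^{-c_2}$, where first $c_1$ and then $c_2$ is chosen sufficiently large in terms of $\Delta$. Two lemmas justify the steps of the algorithm.

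\begin{lemma}\label{lem2}
Assume (A1)--(A2). Suppose that the estimates from batch 0 satisfy $\|\hat\rho_B-\rho_B\|\le\eta_0$ for all $|B|\le2$, and let $\eta_v=\sum_{e\ni v}\|\hat\rho_e-\rho_e\|$. Then step (a) returns the true graph and bond dimensions. Except with probability at most $\Delta p2^{-n}$ over its internal randomness, step (b) returns $\tilde A_v=A_v+O(\eta_v)$ for all $v$, where $(A_v)$ is a well-conditioned version of the tensors.
\end{lemma}

\begin{lemma}\label{lem3}
Suppose that the hypotheses and the conclusion of Lemma \ref{lem2} hold, and define $\Gamma_e$ by (\ref{popreg}) with $K=K_e$. There are linear maps $\Lambda_{u,e}$ of norm $O(1)$, given in (\ref{Lambda}) in terms of the pilot tensors at the ends of $e$, and a well-conditioned version $(A_u^\bullet)$ such that
\[
\tilde A_u+\sum_{e\ni u}\Lambda_{u,e}[\Gamma_e-\tilde A_e]=A_u^\bullet+O(\bar\eta_u^2)\quad\text{for all }u,
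\]
where $\bar\eta_u$ is the sum of $\eta_v$ over $u$ and its neighbors.
\end{lemma}

\begin{theorem}[Validity of Algorithm \ref{alg1}]\label{thm1}
Under (A1)--(A3), there is $C=(q\kappa)^c$, with $c$ depending only on $\Delta$, for which the following statements hold.
\begin{itemize}
\item[(i)] Let $0<\delta<1$ and $n\ge C\log(p/\delta)$. With probability at least $1-\delta$, the graph and the bond dimensions are recovered exactly, and some version of the tensors satisfies
\begin{equation}\label{localrate}
\max_v\frac{\|\hat A_v-A_v\|}{\|A_v\|}\le C\sqrt{\frac{\log(p/\delta)}{n}} .
\end{equation}
\item[(ii)] For every $n$, $\ \mE\,\ell(\hat\psi,\psi)\le Cp/n$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) does not follow from part (i). Adding $p$ local errors of size $n^{-1/2}$ gives an infidelity of order $p^2/n$, and there is no decay of correlations with which to improve this bound. The improvement comes from the second identity in (\ref{popreg}). It makes the leading error of each regression centered even after conditioning on the outcomes at all other sites.
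\end{remark}

The dependence on $p$ and $n$ in part (ii) is optimal, even when the graph is known and all copies may be measured jointly.

\begin{theorem}[Lower bound]\label{thm2}
Fix a graph satisfying (A1) and bond dimensions with $r_v\le q$ for all $v$. If $n\ge\max(p,q)$, then every estimator based on $n$ copies has $\mE\,\ell(\hat\psi,\psi)\ge p/(512\Delta n)$ for some PEPS on this graph with $\kappa=1$.
\end{theorem}

\subsection{Normal and Generic PEPS}

Injectivity requires $q\ge r_v$, which fails for a square lattice with one qubit per site. The map $A_R$ of a larger region $R$ can still be injective, and a PEPS with this property is called {\it normal}. We consider the square lattice on a torus with a common bond dimension $D$. For an integer $L\ge2$, call a set {\it thick} if each of its maximal horizontal and vertical runs of consecutive sites has length at least $L$. Conditions (B1)--(B2) of the Appendix require the singular values of $A_R$ to be at least $1/\kappa$ for thick sets of bounded size.

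Under these conditions, one can merge blocks of sites and apply Theorem \ref{thm1}, whose proof is unchanged if the sites have different dimensions bounded by $q$. This attains the rate $p/n$, but it returns a network with larger bonds. Algorithm \ref{algS2} of the Appendix recovers the original tensors.

\begin{theorem}[Validity of Algorithm \ref{algS2}]\label{thm3}
Under (B1), (B2) and (A3), there is $C=(2\kappa)^c$, with $c$ depending only on $(q,D,L)$, for which the following holds. If $n\ge C\log(p/\delta)$, then with probability at least $1-\delta$ the algorithm returns tensors of bond dimension $D$ that satisfy (\ref{localrate}) for some version, and
\[
\ell(\hat\psi,\psi)\le Cp^2\log(p/\delta)/n .
\]
\end{theorem}

Since $C$ is polynomial in $\kappa$, the theorem covers small random perturbations of arbitrary networks.

\begin{corollary}[Generic PEPS]\label{cor1}
Fix $q,D\ge2$, let $L=4\lceil\log_2D\rceil$, and assume (B1) and (A3). Let $A_v=A_v^0+\tau Z_v$, where the $A_v^0$ are arbitrary with $\|A_v^0\|\le1$, $0<\tau\le1$, and all entries of the $Z_v$ are independent standard complex Gaussians. There is $c=c(q,D)$ such that, for $\epsilon,\delta\in(0,1/2)$ and $n\ge\{p/(\tau\delta)\}^c/\epsilon^2$, Algorithm \ref{algS2} returns a PEPS of bond dimension $D$ within trace distance $\epsilon$ of $\psi$ with probability at least $1-2\delta$.
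\end{corollary}

\subsection{Computational Complexity}

We count arithmetic operations, and charge a cubic cost for an eigenvalue or singular value decomposition. Step (a) of Algorithm \ref{alg1} averages $n$ matrices of order at most $q^2$ for each pair of sites. Steps (b) and (c) use only matrices of order polynomial in $q$, with at most $n$ random trials per bond. The total cost is therefore at most $q^cp^2n$, for an absolute constant $c$. If the graph is known, it is at most $q^cpn$, which is linear in the number of recorded outcomes. For fixed $(q,D,L)$, the cost of Algorithm \ref{algS2} is also a constant multiple of $pn$. In both algorithms, the regressions for different bonds can be run in parallel.

\section{Discussion}

This paper has shown that well-conditioned injective PEPS, and generic PEPS on a torus, can be learned in polynomial time from single-site measurements. The environment of a bond is the quantity that makes contraction hard, but for estimation it is only the design matrix of a regression. For the same reason, the results give no efficient way of computing global properties of the learned state.

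The results have several limitations. The rate in Theorem \ref{thm1} is optimal in $p$ and $n$, but the powers of $q$ and $\kappa$ have not been optimized, and no numerical study has been made. We do not know whether the factor $p^2$ in Theorem \ref{thm3} can be reduced to $p$ while keeping the original bond dimension. Finally, networks with an exact virtual symmetry, such as those describing topological order, are not injective on any block and are not covered.

\appendix
\bigskip
\noindent{\Large\bf Appendix}

\section{Conditions for Theorems \ref{thm1} and \ref{thm3}}

\begin{itemize}
\item[(A1)] Every site has degree between 1 and a known bound $\Delta$. The graph and the bond dimensions are otherwise unknown.
\item[(A2)] Each $A_v$ is injective with singular values in $[1/\kappa,1]$, where $\kappa\ge1$ is known.
\item[(A3)] Each site is measured with a known positive operator-valued measure. The recorded Hermitian matrix satisfies $\|S_x\|\le q$, and $\mE S_x=\rho$ whenever the site is in the state $\rho$.
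\item[(B1)] The graph is a known square lattice on a torus with both sides longer than $4L$. All bonds have a known dimension $D\ge2$.
\item[(B2)] $\|A_v\|=1$ for all $v$. For every thick set $R$ contained in a $4L\times4L$ square, $A_R$ is injective with singular values at least $1/\kappa$, where $\kappa\ge1$ is known.
\end{itemize}

\section{Supplementary Materials}
\setcounter{equation}{0}\renewcommand{\theequation}{S\arabic{equation}}
\setcounter{algorithm}{0}\renewcommand{\thealgorithm}{S\arabic{algorithm}}

Section \ref{SM1} describes the pilot estimator and proves Lemmas \ref{lem1}--\ref{lem3} and Theorem \ref{thm1}. Section \ref{SM2} proves the lower bound, and Section \ref{SM3} treats normal and generic PEPS. We use Weyl's inequalities and the Davis--Kahan theorem. We also use the fact that a sufficiently small $O(\eta)$ perturbation of a well-conditioned matrix is well conditioned and changes its pseudo-inverse by $O(\eta)$.

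\subsection{Proofs for Algorithm \ref{alg1}}\label{SM1}

\subsubsection{Proof of Lemma \ref{lem1}}

\begin{proof}
Take the product of $\omega_e$ over all bonds with an endpoint outside $B\cup N$, apply the tensors outside $B\cup N$, and call the result $\chi$. None of these bonds touches $B$, because every bond leaving $B$ ends in $N$. For a vector $y$ on the legs of $N$ that point to $B$, let $Ty=(A_N\otimes I)(y\otimes\chi)$. Then
\[
\psi\ \propto\ (A_B\otimes T)\bigotimes_{e\text{ leaving }B}\omega_e ,
\]
and in particular $\chi\ne0$. The singular values of $T/\|\chi\|$ lie between the smallest and the largest singular value of $A_N$. Taking the partial trace gives $\rho_B=A_B\sigma_BA_B^*$, with $\sigma_B$ a positive multiple of the transpose of $T^*T$.
\end{proof}

Under (A2), $A_B$ is $\bigotimes_{v\in B}A_v$ composed with an isometry, so its singular values lie in $[\kappa^{-|B|},1]$. For $|B|\le2$, we can take $|N|\le2\Delta$. Since $\tr\rho_B=1$, it follows that $\sigma_B$ is well conditioned. The same holds for every well-conditioned version of the tensors.

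\subsubsection{The Pilot Estimator}

For a bond $e=\{u,v\}$, write $D=D_e$, $r_u=Dm$ and $r_v=Dm'$. At both sites, list the leg of $e$ first.

\begin{algorithm}[Pilot estimation]\label{algS1}
Run steps (i)--(iv) for each bond, and then step (v) for each site.
\begin{itemize}
\item[(i)] Let the columns of $U_u$ and $U_v$ be $r_u$ and $r_v$ leading orthonormal eigenvectors of the two partial traces of $\hat\rho_e$. Put $\hat\rho'=(U_u\otimes U_v)^*\hat\rho_e(U_u\otimes U_v)$. On pairs of square matrices of orders $r_u$ and $r_v$, with the Frobenius inner product, define the Hermitian form
\[
\hat Q(X,Y)=\tr\{(X\otimes I-I\otimes Y)\hat\rho'(X\otimes I-I\otimes Y)^*\}.
\]
Let $(X_i,Y_i)$ be orthonormal eigenvectors for its $D^2$ smallest eigenvalues, and let $X(g)=\sum_ig_iX_i$.

\item[(ii)] Draw a standard complex Gaussian $g\in\mC^{D^2}$, and compute an eigenvalue $\lambda$ of $X(g)$. Accept if $\|g\|\le2D$ and the $(m+1)$th smallest singular value of $X(g)-\lambda I$ is at least $\gamma$. Otherwise repeat, making at most $n$ draws. Let the columns of $W$ be right singular vectors for the $m$ smallest singular values.

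\item[(iii)] Let the $r_u\times m$ matrices $W_1,\ldots,W_D$ be the $D$ leading left singular vectors of the linear map $h\mapsto X(h)W$. Form the square matrix $T=(W_1,\ldots,W_D)$.

\item[(iv)] Put $X_{ab}=T(\ket a\bra b\otimes I)T^{-1}$, and let $Y_{ab}$ minimize $\hat Q(X_{ab},Y)$ over $Y$. Set $F^{u,e}_{ab}=U_uX_{ab}U_u^*$ and $F^{v,e}_{ba}=U_vY_{ab}U_v^*$.

\item[(v)] For each multi-index $\ba=(a_e)_{e\ni v}$, put $F_\ba=\prod_{e\ni v}F^{v,e}_{a_e1}$, in a fixed order. Let $x$ be a unit vector maximizing $\|F_\bone x\|$, where $\bone=(1,\ldots,1)$. Define $\tilde A_v\ket\ba=F_\ba x$.
\end{itemize}
\end{algorithm}

Splitting a matrix algebra by a random element is a standard device; see, e.g., \citet{Murota10}. The net argument used below for step (ii) follows an idea of \citet{Banks23}.

\subsubsection{Proof of Lemma \ref{lem2}}

\begin{proof}
For $|B|\le2$, both $A_B$ and $\sigma_B$ are well conditioned. Hence the nonzero eigenvalues of $\rho_B$ are at least $2\gamma$ if $c_1$ is large. Since $\eta_0<\gamma$, step (a) finds all ranks correctly, and thus the graph and the bond dimensions. Now fix $e=\{u,v\}$ and let $\eta=\|\hat\rho_e-\rho_e\|$.

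{\it Step (i).} All eigenvalues of the estimated marginal of $u$ after the first $r_u$ are $O(\eta)$. Therefore $(I-U_uU_u^*)\rho_u=O(\eta)$, which gives $U_uU_u^*A_u=A_u+O(\eta)$. The square matrix $A_u'=U_u^*A_u$ is thus well conditioned, and
\begin{equation}\label{lift}
U_uA_u'=A_u+O(\eta),\qquad (A_u')^{-1}U_u^*=(U_uA_u')^+=A_u^++O(\eta).
\end{equation}
The same holds at $v$. Define $Q$ as $\hat Q$, but with $\rho_e$ in place of $\hat\rho_e$ and with the same $U_u,U_v$. Then $\hat Q-Q=O(\eta)$. Write
\[
\bar X=(A_u')^{-1}XA_u'=M\otimes I+X^\circ,\qquad
\bar Y=(A_v')^{-1}YA_v'=M'\otimes I+Y^\circ,
\]
where $X^\circ$ and $Y^\circ$ have zero partial trace over the legs other than that of $e$. By Lemma \ref{lem1},
\[
Q(X,Y)=\|(A_u'\otimes A_v')(\bar X\otimes I-I\otimes\bar Y)J_e\sigma_e^{1/2}\|_F^2 .
\]
Up to factors $O(1)$ in both directions, this equals
\begin{equation}\label{gap}
\|(\bar X\otimes I-I\otimes\bar Y)J_e\|_F^2
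=\frac{mm'}{D}\|M-(M')^T\|_F^2+\frac{m'}{D}\|X^\circ\|_F^2+\frac mD\|Y^\circ\|_F^2 .
\end{equation}
Here we used (\ref{transpose}). The cross terms vanish because $J_eJ_e^*$ is $\omega_e\omega_e^*$ tensored with the identity on the other legs. So the kernel of $Q$ has dimension $D^2$ and consists of the pairs
\begin{equation}\label{kernel}
\big(A_u'(M\otimes I)(A_u')^{-1},\ A_v'(M^T\otimes I)(A_v')^{-1}\big),
\end{equation}
and the nonzero eigenvalues of $Q$ have inverses $O(1)$. By the Davis--Kahan theorem, each $(X_i,Y_i)$ is within $O(\eta)$ of its projection onto the kernel. Consequently,
\begin{equation}\label{Mg}
X(g)=A_u'\{M(g)\otimes I\}(A_u')^{-1}+O(\eta\|g\|),
\end{equation}
where $g\mapsto M(g)$ is a well-conditioned linear bijection onto the $D\times D$ matrices.

{\it Acceptance in step (ii).} The Gaussian matrix $M(g)$ has covariance at least $s^2I$, where $s\le1$ and $1/s=O(1)$. It is therefore distributed as $M_0+sZ$, with $Z$ a standard complex Gaussian matrix independent of $M_0$.

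Fix $z\in\mC$, and suppose that the second smallest singular value of $M(g)-zI$ is at most $2t$. Then some unit vector with last coordinate zero has an image of norm at most $2t$. Hence one of the first $D-1$ columns is within $2t\sqrt D$ of the span of the other $D-2$. This span has complex codimension at least two. Conditioning on $M_0$ and on the other columns, we see that the event has probability at most $D(2t\sqrt D/s)^4/2=8D^3t^4/s^4$.

For $t\le1$, the disk $|z|\le2D$ has a $t$-net with at most $25D^2/t^2$ points. Take $t=s^2/(30D^{5/2})$. With probability at least $3/4$, the second smallest singular value of $M(g)-zI$ then exceeds $t$ on the whole disk. Also, $\|g\|\le2D$ with probability at least $3/4$, and this implies $|\lambda|\le2D$. When both events hold, (\ref{Mg}) shows that the draw is accepted, provided that $c_1$ and $c_2$ are large. Thus all $n$ draws fail with probability at most $2^{-n}$. A union bound over the bonds gives the stated probability. From now on $c_1$ is fixed, so $1/\gamma=O(1)$.

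{\it Steps (ii) and (iii).} Consider an accepted draw. Since $X(g)-\lambda I$ is singular, (\ref{Mg}) gives a unit vector $y\in\mC^D$ with $\{M(g)-\lambda I\}y=O(\eta)$. The matrix $W_0=A_u'(y\otimes I_m)$ is well conditioned and satisfies $\{X(g)-\lambda I\}W_0=O(\eta)$. The acceptance rule then yields $(I-WW^*)W_0=O(\eta)$. Hence $G'=(W^*W_0)^{-1}$ exists and is well conditioned, and
\[
W=A_u'(y\otimes G')+O(\eta).
\]
The map $h\mapsto X(h)W$ is therefore within $O(\eta)$ of $h\mapsto A_u'\{M(h)y\otimes G'\}$. The latter has rank $D$, and its nonzero singular values have inverses $O(1)$. It follows that $W_a=A_u'(y_a\otimes G')+O(\eta)$ for some vectors $y_a\in\mC^D$. The $W_a$ are orthonormal, so $G=(y_1,\ldots,y_D)$ is well conditioned, and $T=A_u'(G\otimes G')+O(\eta)$.

{\it Step (iv).} The matrix $X_{ab}$ is within $O(\eta)$ of the first member of the pair (\ref{kernel}) with $M=G\ket a\bra bG^{-1}$. By (\ref{gap}), the form $Y\mapsto Q(0,Y)$ is well conditioned. Comparing the normal equations of $\hat Q$ and $Q$ shows that $Y_{ab}$ is within $O(\eta)$ of the second member of that pair. Using (\ref{lift}), we obtain
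\begin{equation}\label{units}
\begin{split}
F^{u,e}_{ab}&=A_u(G\ket a\bra bG^{-1}\otimes I)A_u^++O(\eta),\\
F^{v,e}_{ab}&=A_v(G^{-T}\ket a\bra bG^{T}\otimes I)A_v^++O(\eta).
\end{split}
\end{equation}

{\it Step (v).} On every bond, absorb $G$ into $A_u$ and $G^{-T}$ into $A_v$. This gives a well-conditioned version, still denoted by $(A_v)$. For this version, (\ref{units}) and $A_v^+A_v=I$ imply
\[
F_\ba=A_v\ket\ba\bra\bone A_v^++O(\eta_v).
\]
The matrix $A_v\ket\bone\bra\bone A_v^+$ is a nonzero idempotent, so $\|F_\bone x\|\ge1-O(\eta_v)$. Hence $\alpha_v=\bra\bone A_v^+x$ and its inverse are $O(1)$, and $\tilde A_v=\alpha_vA_v+O(\eta_v)$. The version $(\alpha_vA_v)$ has the required properties.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem3}}

\begin{proof}
We first define the maps. For an operator $F$ on the legs of $u$, let $\mathcal E_eF$ be its normalized partial trace over the leg of $e$, tensored with the identity on that leg. Let $\nu_e(F)$ be its normalized partial trace over all the other legs, and let $\mu_e(F)$ be the traceless part of $\nu_e(F)$. A matrix on one leg is understood to act as the identity on the others. For a matrix $H$ of the same shape as $\tilde A_u$, put
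\[
\mathcal P_eH=\tilde A_u\,\mathcal E_e(\tilde A_u^+H),\qquad
\mathcal Q_eH=\tilde A_u\,\mu_e(\tilde A_u^+H).
\]
For $e=\{u,v\}$ and a matrix $Y$ of the same shape as $\tilde A_e$, define
\[
\Phi_{u,e}[Y]\ket{a,i}=\frac{\sqrt D}{m'}\sum_{j=1}^{m'}\big(I\otimes\bra{a,j}\tilde A_v^+\big)Y\ket{i,j}.
\]
Here $a$ indexes the leg of $e$, while $i$ and $j$ index the remaining legs of $u$ and $v$. Substituting the definition of $J_e$ gives
\begin{equation}\label{Phi}
\Phi_{u,e}[(H\otimes H')J_e]=H\,\nu_e(\tilde A_v^+H')^T .
\end{equation}
Finally, list the bonds at $u$ as $e_1,\ldots,e_k$, and set
\begin{equation}\label{Lambda}
\Lambda_{u,e_i}=\mathcal P_{e_1}\cdots\mathcal P_{e_{i-1}}\big(1-\tfrac12\mathcal Q_{e_i}\big)\Phi_{u,e_i}.
\end{equation}
These maps are $O(1)$ because the pilot tensors are well conditioned.

Take the version in Lemma \ref{lem2}, and let $H_u=A_u-\tilde A_u=O(\eta_u)$. Since $K_e\tilde A_e=I$, expanding $\Gamma_e=A_e(K_eA_e)^{-1}$ gives $\Gamma_e-\tilde A_e=Y_e+O(\eta_u^2+\eta_v^2)$, where
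\begin{align*}
Y_e&=(I-\tilde A_eK_e)(H_u\otimes\tilde A_v+\tilde A_u\otimes H_v)J_e\\
&=\big\{(1-\mathcal P_e)H_u\otimes\tilde A_v+\tilde A_u\otimes(1-\mathcal P_e)H_v\big\}J_e .
\end{align*}
The second equality uses $J_eJ_e^*(F\otimes I)J_e=(\mathcal E_eF\otimes I)J_e$ and its analogue at $v$. Let $M_{u,e}=\mu_e(\tilde A_u^+H_u)$. By (\ref{Phi}),
\[
\Phi_{u,e}[Y_e]=(1-\mathcal P_e)H_u+\tilde A_uM_{v,e}^T,\qquad
\mathcal Q_e\Phi_{u,e}[Y_e]=\tilde A_u(M_{u,e}+M_{v,e}^T).
\]
Therefore
\[
\big(1-\tfrac12\mathcal Q_e\big)\Phi_{u,e}[Y_e]=(1-\mathcal P_e)H_u+\tilde A_u\Theta_{u,e},
\qquad \Theta_{u,e}=\tfrac12(M_{v,e}^T-M_{u,e}).
\]
For $e'\ne e$, the map $\mathcal P_{e'}$ fixes $\tilde A_u\Theta_{u,e}$. Also, $\mathcal P_{e_1}\cdots\mathcal P_{e_k}H_u=f_u\tilde A_u$, where $f_u=\tr(\tilde A_u^+H_u)/r_u$. The sum over the bonds at $u$ thus telescopes, and
\[
\tilde A_u+\sum_{e\ni u}\Lambda_{u,e}[Y_e]
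=A_u+\tilde A_u\Big(\sum_{e\ni u}\Theta_{u,e}-f_uI\Big)
=A_u^\bullet+O(\bar\eta_u^2),
\]
where $A_u^\bullet=\exp(-f_u)A_u\bigotimes_{e\ni u}\exp(\Theta_{u,e})$. Since $\Theta_{v,e}=-\Theta_{u,e}^T$, the family $(A_u^\bullet)$ is an exact version of the tensors. It is well conditioned because $f_u$ and $\Theta_{u,e}$ are $O(\eta_0)$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm1}}

\begin{proof}
For $|B|\le2$, the entries of $\hat\rho_B$ are averages of independent variables bounded by $q^2$. Hoeffding's inequality and a variance calculation give $C_0=O(1)$ such that, in every batch,
\begin{equation}\label{conc}
P(\|\hat\rho_B-\rho_B\|>t)\le C_0\exp(-nt^2/C_0),\qquad
\mE\|\hat\rho_B-\rho_B\|^2\le C_0/n .
\end{equation}
Let $\mathcal A_0$ be the event that the hypothesis of Lemma \ref{lem2} holds and that a draw is accepted for every bond. Let $\zeta_e=\|\hat\rho_e-\rho_e\|$ for the estimate used in step (c). Let $\mathcal A$ be the event that $\mathcal A_0$ holds and $\zeta_e\le\eta_0$ for all $e$. Then
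\begin{equation}\label{bad}
P(\mathcal A^c)\le C_1p^2\exp(-n/C_1),\qquad C_1=O(1).
\end{equation}

On $\mathcal A_0$, the matrix $K_e\rho_eK_e^*=(K_eA_e)\sigma_e(K_eA_e)^*$ is well conditioned by Lemma \ref{lem1}. Define
\[
\Xi_e=(I-\Gamma_eK_e)\hat\rho_eK_e^*(K_e\rho_eK_e^*)^{-1}.
\]
By (\ref{popreg}), $(I-\Gamma_eK_e)\hat\rho_e=O(\zeta_e)$. On $\mathcal A$, we therefore have
\[
\hat\Gamma_e-\Gamma_e=(I-\Gamma_eK_e)\hat\rho_eK_e^*(K_e\hat\rho_eK_e^*)^{-1}=\Xi_e+O(\zeta_e^2).
\]
Put $T_{u,e}=\Lambda_{u,e}[\Xi_e](A_u^\bullet)^+=O(\zeta_e)$ and $\theta_u=\bar\eta_u+\sum_{e\ni u}\zeta_e$. Lemma \ref{lem3} gives, on $\mathcal A$,
\begin{equation}\label{expansion}
\hat A_u=\Big(I+\sum_{e\ni u}T_{u,e}\Big)A_u^\bullet+O(\theta_u^2).
\end{equation}
In particular, $\hat A_u=A_u^\bullet+O(\theta_u)$. Part (i) follows from (\ref{conc}), (\ref{bad}) and a union bound.

For part (ii), we may assume that $n\ge C_2p$ for a large $C_2=O(1)$, since $\ell\le1$. Enumerate all the bonds as $e_1,\ldots,e_k$, where $k\le\Delta p$. For $e=\{u,v\}$, let $V_e=(I+T_{u,e})\otimes(I+T_{v,e})$. Define $\phi_0=\psi$ and $\phi_j=V_{e_j}\phi_{j-1}$. On $\mathcal A$, the matrix $\{\prod_{e\ni u}(I+T_{u,e})\}A_u^\bullet$, with later bonds placed to the left, is well conditioned. So (\ref{expansion}) can be rewritten as
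\[
\hat A_u=(I+R_u)\Big\{\prod_{e\ni u}(I+T_{u,e})\Big\}A_u^\bullet,\qquad R_u=O(\theta_u^2).
\]
Thus $\hat\psi$ is proportional to $\hat\phi=\{\bigotimes_u(I+R_u)\}\phi_k$, and $\ell(\hat\psi,\psi)\le\|\hat\phi-\psi\|^2$. Let $s=\sum_u\|R_u\|$. If $s\le1$, then $\|\hat\phi-\psi\|\le\exp(s)\|\phi_k-\psi\|+\exp(s)-1$. If $s>1$, then $\ell\le s$. In both cases,
\begin{equation}\label{split}
\ell(\hat\psi,\psi)\le15\|\phi_k-\psi\|^2+8s\quad\text{on }\mathcal A .
\end{equation}
By (\ref{conc}), $\mE(s1_{\mathcal A})=O(p/n)$.

It remains to bound $\phi_k-\psi$. Condition on batch 0 and on the random draws, and suppose that $\mathcal A_0$ holds. We do not condition on $\mathcal A$. Let $\mathcal F_j$ be generated by the outcomes used in step (c) for $e_1,\ldots,e_j$, and consider $e=e_j$. Bonds of other colors use other copies, and the other bonds of the same color are disjoint from $e$. Given $\mathcal F_{j-1}$, the copies used for $e$ are therefore still independent, and each is conditioned only on outcomes outside $e$.

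By (A3), the conditional mean of $S_{x_u}\otimes S_{x_v}$ in such a copy is the conditional state of the two sites. This state is proportional to $\tr_{\bV\setminus e}(\Pi\psi\psi^*)$, where $\Pi$ is a positive operator acting outside $e$. The operator $I-\Gamma_eK_e$ commutes with $\Pi$ and annihilates $\psi$, so it annihilates the conditional state. Given $\mathcal F_{j-1}$, the matrix $\Xi_e$ is thus an average of independent centered matrices, each of which is $O(1)$. Hence
\[
\mE(\Xi_e\mid\mathcal F_{j-1})=0,\qquad \mE(\|\Xi_e\|^2\mid\mathcal F_{j-1})=O(1/n),\qquad \Xi_e=O(1).
\]
Both $V_e-I$ and $V_e^*V_e-I$ are the sum of a real-linear function of $\Xi_e$ and a remainder $O(\|\Xi_e\|^2)$. For some $C_3=O(1)$, it follows that
\[
\|\mE(V_e\mid\mathcal F_{j-1})-I\|\le C_3/n,\qquad
\|\mE(V_e^*V_e\mid\mathcal F_{j-1})-I\|\le C_3/n .
\]
Since $\phi_{j-1}$ is $\mathcal F_{j-1}$-measurable, induction on $j$ gives, for $C_2$ large,
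\[
\mE\|\phi_j\|^2\le(1+C_3/n)^j\le1+2C_3k/n\le2,\qquad
\|\mE\phi_k-\psi\|\le\frac{C_3}{n}\sum_{j<k}\mE\|\phi_j\|\le2C_3k/n .
\]
Therefore
\[
\mE\|\phi_k-\psi\|^2=\mE\|\phi_k\|^2-1-2\operatorname{Re}\langle\psi,\mE\phi_k-\psi\rangle\le6C_3k/n .
\]
Finally, $n\ge p$ and (\ref{bad}) give $P(\mathcal A^c)\le2C_1^3p^2/n^2=O(p/n)$. Combining these bounds with (\ref{split}) proves part (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{SM2}

\begin{proof}
We use Assouad's method. The graph has at least $p/2$ bonds, so it has a matching of size $k\ge p/(4\Delta)$. Start from arbitrary isometries $A_v$, and let $a=1/(8n)$. For each matched bond, choose $t_e$ with $4\sin^2(t_e)/D_e=a$, which is possible because $D_e\le q\le n$. Given $s\in\{-1,1\}^k$, absorb
\[
\operatorname{diag}\{\exp(\mathrm i s_et_e),\exp(-\mathrm i s_et_e),1,\ldots,1\}
\]
into the tensor at one fixed end of each matched bond. The resulting states $\psi_s$ have $\kappa=1$ and satisfy $\langle\psi_s,\psi_{s'}\rangle=(1-a)^{h(s,s')}$, where $h$ is the Hamming distance. Since $2ak\le1$, we have $\ell(\psi_s,\psi_{s'})\ge a\,h(s,s')$.

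Let $\psi_{\hat s}$ be the member of this family closest to $\hat\psi$. The triangle inequality for the trace distance gives $\ell(\hat\psi,\psi_s)\ge a\,h(\hat s,s)/4$. If $h(s,s')=1$, the trace distance between $n$ copies of $\psi_s$ and of $\psi_{s'}$ is at most $\sqrt{2na}=1/2$. Under the uniform prior on $s$, each coordinate of $\hat s$ is therefore wrong with probability at least $1/4$. The Bayes risk is at least $ak/16\ge p/(512\Delta n)$.
\end{proof}

\subsection{An Algorithm for Normal PEPS}\label{SM3}

In this section, the factor hidden in $O(\cdot)$ is $(2\kappa)^c$, with $c$ depending only on $(q,D,L)$. The term well conditioned and the constants $\gamma$ and $\eta_0$ are modified accordingly.

\subsubsection{The Algorithm}

To the bond joining $(0,0)$ and $(1,0)$, attach the squares $[1-L,0]\times[0,L-1]$ and $[1,L]\times[1-L,0]$. They are disjoint, and this is the only bond between them. Attach two squares to every other bond by translation and by exchanging the coordinates. For each site $v$, let $B_v$ be the $(L+1)\times(L+1)$ square with lower left corner $v$, and let $B_v^-=B_v\setminus\{v\}$.

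\begin{algorithm}[Markov neighborhood regression for normal PEPS]\label{algS2}
Use all $n$ copies to estimate the marginals.
\begin{itemize}
\item[(a)] (Bond estimation) For each bond $e$, treat its two squares $R$ and $R'$ as two sites. Run steps (i)--(iv) of Algorithm \ref{algS1} to obtain $F^{R,e}_{ab}$ and $F^{R',e}_{ab}$.

\item[(b)] (Subset regression) For each $B\in\{B_v,B_v^-\}$ and each bond $e$ leaving $B$, let $R$ be the square of $e$ that contains the endpoint of $e$ in $B$. Regress $F^{R,e}_{ab}$ on the operators of $B$ by setting
\[
F^{B,e}_{ab}=\tr_{R\setminus B}\big(F^{R,e}_{ab}\hat\rho_{R\cup B}\big)\,\hat\rho_B^{\,+},
\]
where the eigenvalues of $\hat\rho_B$ below $\gamma$ are first set to zero. Apply step (v) of Algorithm \ref{algS1} to these matrices to obtain $\tilde A_B$.

\item[(c)] (Tensor extraction) In $(\tilde A_{B_v^-}^+\otimes I)\tilde A_{B_v}$, fix at 1 the input and output indices of all bonds that leave both $B_v$ and $B_v^-$. The remaining indices are the physical index of $v$ and the indices of its four bonds. Return this array as $\hat A_v$.
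\end{itemize}
\end{algorithm}

\subsubsection{Proof of Theorem \ref{thm3}}

\begin{proof}
The algorithm uses a bounded number of marginals per site, each on at most $2(L+1)^2$ sites. As in (\ref{conc}), with probability at least $1-\delta/2$ all their errors are at most $\eta=O(\sqrt{\log(p/\delta)/n})$. The assumption on $n$ gives $\eta\le\eta_0$.

Let $B$ be one of the sets $R$, $R'$, $R\cup R'$, $B_v$ and $B_v^-$. It is thick, it lies in a $2L\times2L$ square, and it meets every row and column in an interval. Its complement in the concentric $4L\times4L$ square is therefore a thick Markov neighborhood of $B$. By (B2) and Lemma \ref{lem1}, $\rho_B=A_B\sigma_BA_B^*$, where $A_B$ and $\sigma_B$ are well conditioned. Moreover, $A_{R\cup R'}=(A_R\otimes A_{R'})J_e$.

These are the only properties used to derive (\ref{units}). Hence (\ref{units}) holds for the two squares of every bond, except with a further probability of at most $2p2^{-n}\le\delta/2$. Absorb each pair $G,G^{-T}$ into the tensors at the ends of its bond. The maps $A_B$ of the thick sets in (B2) remain well conditioned. For this version, $F^{R,e}_{ab}=F+O(\eta)$ with $F=A_R\ket a\bra b_eA_R^+$, where the subscript indicates the leg on which the matrix acts.

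In step (b), put $Y=A_B\ket a\bra b_eA_B^+$. Applying either $F$ or $Y$ to $\psi$ inserts $\ket a\bra b$ on the same leg of the network, so $F\psi=Y\psi$. It follows that $\tr_{R\setminus B}(F\rho_{R\cup B})=Y\rho_B$. Since $\rho_B\rho_B^+$ is the projection onto the range of $A_B$, we have $Y\rho_B\rho_B^+=Y$. The truncated pseudo-inverse of $\hat\rho_B$ is $\rho_B^++O(\eta)$, so $F^{B,e}_{ab}=Y+O(\eta)$. The analysis of step (v) now gives $\tilde A_B=\alpha_BA_B+O(\eta)$, where $\alpha_B$ and its inverse are $O(1)$.

The map $A_{B_v}$ inserts $\omega_e$ on the two bonds between $v$ and $B_v^-$, and then applies $A_{B_v^-}\otimes A_v$. Multiplication by $A_{B_v^-}^+\otimes I$ removes the first factor. Step (c) therefore returns
\[
\hat A_v=\frac{\alpha_{B_v}}{D\,\alpha_{B_v^-}}A_v+O(\eta).
\]
Absorbing these scalars into the version proves (\ref{localrate}).

Finally, partition the torus into rectangles with side lengths in $[L,2L)$. Each rectangle $R$ is thick, so its estimated map satisfies $\hat A_R=A_R+O(\eta)=(I+H_R)A_R$, with $H_R=O(\eta)$. Thus $\hat\psi\propto\{\bigotimes_R(I+H_R)\}\psi$. With $s=\sum_R\|H_R\|$, we obtain
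\[
\ell(\hat\psi,\psi)\le\min[1,\{\exp(s)-1\}^2]\le4s^2=O(p^2\eta^2).\qedhere
\]
\end{proof}

\subsubsection{Proof of Corollary \ref{cor1}}

\begin{proof}
Let $b=\lceil\log_2D\rceil$, and let $R$ be a thick subset of a $4L\times4L$ square. We first construct tensors for which $A_R$ is injective. Color the square as a checkerboard. Cut each maximal horizontal run of $R$ into two parts with at least $2b$ sites each, and fix the index of the bond between the parts at 1. Within each part, let the horizontal bonds copy the index of the leg that leaves $R$ at its outer end. Each part contains at least $b$ black sites. Let $b$ of them display the binary digits of that index as their physical values, and let the other black sites display a constant. Treat the vertical runs in the same way, using the white sites. Then $A_R$ maps distinct basis vectors to nonzero multiples of distinct basis vectors, so it is injective.

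Consequently, some maximal minor $f$ of $A_R$ is a nonzero homogeneous polynomial in the tensor entries. Up to translation there are finitely many sets $R$, so $f$ and its degree $k$ range over a finite list that depends only on $(q,D)$. Distinct monomials in independent standard complex Gaussians are orthogonal. Hence
\[
\mE|f(A^0+\tau Z)|^2\ge\tau^{2k}\,\mE|f(Z)|^2>0 .
\]
The inequality of \citet[Theorem 8]{CW01} states that a nonzero real polynomial $g$ of degree at most $k$ in independent Gaussian variables satisfies
\[
P\{|g|\le t(\mE g^2)^{1/2}\}\le c_0kt^{1/k}\quad\text{for all }t>0,
\]
where $c_0$ is an absolute constant. Apply it to the real or the imaginary part of $f(A^0+\tau Z)$, whichever has the larger second moment. A union bound over all sets $R$ shows that, with probability at least $1-\delta/2$, every chosen minor has modulus at least $(\tau\delta/p)^{c}$. By Markov's inequality, with probability at least $1-\delta/2$ we also have $\|A_v\|\le1+(2qD^4p/\delta)^{1/2}$ for all $v$.

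Now rescale each $A_v$ to have norm one. Then $\|A_R\|\le1$, so the smallest singular value of $A_R$ is at least the modulus of any maximal minor. Thus (B2) holds with $\kappa=\{p/(\tau\delta)\}^{c'}$, where $c'=c'(q,D)$, with probability at least $1-\delta$. The corollary follows from Theorem \ref{thm3} with this value of $\kappa$.
\end{proof}

\end{document}
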